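\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\pr}{\mathbb P}\newcommand{\ind}{\mathbf 1}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}\newcommand{\fg}{\mathfrak g}\newcommand{\bw}{\bar w}
\newcommand{\Leb}{\operatorname{Leb}}\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Limit law for the maximum for a random permutation]{The limit law of the maximum of the characteristic polynomial for a random permutation matrix}
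\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_N$ be the logarithm of the maximum modulus, on the unit circle, of the characteristic polynomial of a uniform $N\times N$ permutation matrix. Cook and Zeitouni found the leading order of $M_N$, and Lu recently found the correction of order $\log\log N$. We prove that $M_N$, minus an explicit random centering, converges in law to a randomly shifted Gumbel variable. The centering involves the probability that a Gaussian walk stays below a ceiling made from the logarithms of the cycle lengths. We also show that the error in the previously known expansion has exact order $\sqrt{\log\log N}$ and is asymptotically normal. The proof combines a Poisson limit for clusters of high points with monotonicity estimates for Gaussian paths below a rough ceiling.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

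\section{Introduction}

Let $P_N$ be the matrix of a uniform permutation of $N$ letters, with cycle lengths $L_1\le\dots\le L_K$. Write $e(t)=\exp(2\pi\mathrm it)$, $\phi(t)=|1-e(t)|$ and $n=\log N$. We study
\[
M_N=\max_{|z|=1}\log|\det(zI_N-P_N)|=\max_{t\in\R/\Z}\sum_{j\le K}\log\phi(L_jt).
\]
Put $\lambda(s)=\log\int_0^1\phi^s$, and let $\beta\approx11.746$ be the positive solution of $s\lambda'(s)-\lambda(s)=1$. We abbreviate
\[
\lambda=\lambda(\beta),\qquad x_0=\lambda'(\beta)\approx0.6524,\qquad\sigma^2=\beta^2\lambda''(\beta),
\]
so that $\beta x_0=\lambda+1$. Cook and Zeitouni \cite{CZ} proved that $M_N/n\to x_0$ in probability. The sharpest earlier result that we know is the following.

\begin{theorem}[\cite{Lu}]\label{thm:Lu}
We have $\beta M_N=n+\lambda K-(\frac12+2\gamma)\log n+o_\pr(\log n)$.
\end{theorem}

Here $\gamma>1/2$ is the exponent of Mallein and Mi{\l}o\'s \cite{MMwall} for a Brownian motion of variance $\sigma^2$ avoiding a quenched standard Brownian wall. This expansion was conjectured by Cook and Gu \cite{CG}, who proved its analogue for a model with a smooth kernel, continuous frequencies and independent phases. (We rely on \cite{Lu} for the contents of \cite{CG}.) Lu also treats Ewens measures and conditioning on $K$; we consider only the uniform measure.

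For Haar unitary matrices, the corresponding problem was posed by Fyodorov, Hiary and Keating \cite{FHK}. Tightness of the centered maximum was proved in \cite{CMN}, and convergence in law in \cite{PZ}. Our main result gives convergence in law for permutations. Let $(B_j)$ be a centered Gaussian random walk with step variance $\sigma^2$, independent of the permutation. Define
\begin{equation}\label{def:p}
w_j=\log L_j-j,\qquad
p_N=\frac{d}{dx}\,\pr\big(B_j\le w_j\text{ for }1\le j<K,\ B_K\le x\,\big|\,P_N\big)\Big|_{x=n-K}.
\end{equation}

\begin{theorem}[Main result]\label{thm:main}
There are independent random variables $G,Z,Z'$, with $\pr(G\le x)=\exp(-e^{-x})$ and $0<Z,Z'<\infty$ almost surely, such that
\[
\beta M_N-\log N-\lambda K-\log p_N\longrightarrow G+\log Z+\log Z'\qquad\text{in law.}
\]
\end{theorem}

The variable $Z$ is a function of the Poisson limit of the short cycles, and $Z'$ is a function of the Poisson--Dirichlet limit of the long cycles. The centering ignores the arithmetic of the lengths:

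\begin{cor}\label{cor:coarse}
If each $L_j$ in \eqref{def:p} is rounded down to a power of $2$, then $\log p_N$ changes by $O_\pr(1)$. Thus the numbers of cycles in dyadic intervals determine $M_N$ up to a tight error.
\end{cor}

Our second theorem identifies the error in Theorem \ref{thm:Lu}.

\begin{theorem}\label{thm:clt}
There is a finite constant $v\ge1/(8\pi\sigma^4)$ such that
\[
\frac{\beta M_N-\log N-\lambda K+(\frac12+2\gamma)\log\log N}{\sqrt{\log\log N}}\longrightarrow\mathrm N(0,2v)\qquad\text{in law.}
\]
\end{theorem}

In particular $\beta M_N-\lambda K$ is not tight around any deterministic sequence. We have no closed form for $v$ or for the laws of $Z,Z'$.

The use of barriers and of the derivative martingale goes back to the study of branching processes; see \cite{Br,Ai,BDZ}. For branching random walk in a random environment in time, Mallein and Mi{\l}o\'s \cite{MMbrw} found the logarithmic correction. Kriechbaum \cite{Kr} proved tightness, for Gaussian steps, around a centering that contains a quenched ballot probability, and left convergence in law open. The form of our centering comes from these works. From \cite{CZ} we take the conditioning on coarse cycle lengths, the arithmetic notion of distance, and the separate treatment of early generations. Lu also removes the constraint $\sum L_j=N$ in total variation, compares phases cell by cell, and shows that rational resonances between two points are costly. We need versions of the last two devices for any fixed number of points. Our proofs do not use the main theorems of these papers.

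\subsection{Organization of the paper}
Section \ref{sec:overview} describes the argument, and Section \ref{sec:prelim} collects the basic estimates. In Section \ref{sec:main} we deduce Theorem \ref{thm:main} from three propositions. One is proved there, and the others in Sections \ref{sec:count} and \ref{sec:conv}. Section \ref{sec:clt} proves Theorem \ref{thm:clt} and Corollary \ref{cor:coarse}.

\subsection{Notation}
We write $\T=\R/\Z$, $\|t\|$ for the distance to $\Z$, and $x_-=\max(-x,0)$. The notations $f\ll g$ and $f=O(g)$ mean $|f|\le Cg$. Positive constants $c,C$ may change from line to line and may depend on the length of a fixed tuple of points. We always take $N$ large. The density of $B_m$ is $\fg_m$. For $t\in\T^k$ put
\[
\delta_Q(t)=\min\{\|\xi\cdot t\|:\ \xi\in\Z^k,\ 0<|\xi|_1\le Q\}.
\]
For a set $\Gamma$ of paths and $s>0$, we let $\Gamma^s$ be its open $s$-neighborhood in the supremum norm, and $\Gamma^{-s}=((\Gamma^c)^s)^c$.

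Let $\nu(du)=e^{-\lambda}\phi(u)^\beta du$, a probability measure on $\T$. The beta integral gives
\[
\hat\nu(\xi)=\prod_{k=1}^{|\xi|}\frac{k-1-\beta/2}{k+\beta/2}.
\]
These coefficients are absolutely summable, and their moduli decrease with $|\xi|$. We use the following consequences of the values of $\beta$ and $x_0$:
\begin{equation}\label{num}
\beta(\log2-x_0)<\tfrac12,\qquad 2^{\beta-1}e^{-\lambda}<e^{0.8},\qquad|\hat\nu(2)|<\hat\nu(1)^2<0.74,\qquad x_0>\tfrac12\log3.6 .
\end{equation}

\section{Proof overview}\label{sec:overview}

This section is informal. Given the coarse sizes of the cycles, the phases $L_jt$ at a typical point are nearly independent and uniform. Tilting them by $\nu$ turns the partial sums of $\beta\log\phi(L_jt)-\beta x_0$ into a centered walk. At time $j$ there are about $L_j$ essentially different points $t$. This prevents the walk from rising far above $w_j$ at any of them, and explains the appearance of $p_N$.

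We fix a scale $r\asymp n^{1/10}$, reveal the lengths below $2^r$, and reveal the lengths above $N2^{-r}$ to within $N2^{-r}$. For the remaining cycles we ask the walk to stay a distance $r^{1/4}$ below the ceiling. This restriction suppresses tuples of high points that satisfy an approximate linear relation. The clusters of high points then obey a Poisson approximation. Their intensity is $p_N$ times a quantity $\Lambda_r$ that depends only on the two ends of the cycle structure.

To see that $\Lambda_r$ converges, we count the clusters slightly below the maximum. They are numerous, so their number is concentrated. Computing it at the scales $r$ and $2r$ shows that $\Lambda_{2r}\approx\Lambda_r$, with summable errors. A crude lower bound for the maximum then excludes the limit zero.

Finally, the logarithm of a ballot probability is almost additive over scales, and the contributions of different scales are independent. This gives Theorem \ref{thm:clt}.

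\section{Preliminaries}\label{sec:prelim}

\subsection{Gaussian paths below a ceiling}

For $T<\infty$ let $B$ be a Brownian bridge from $0$ to $0$ on $[0,T]$ with variance parameter $\sigma^2$. For $T=\infty$ let it be a Brownian motion. Put $\langle t\rangle=\min(t,T-t)$. For $f$ continuous on a compact set $\cT\subset(0,T)$, let $P(f)=\pr(B\le f\text{ on }\cT)$, and let $\E^f$ denote expectation given this event.

The finite-dimensional densities of $B$ are log-supermodular. By the FKG and Holley inequalities \cite{KR}, decreasing events are positively correlated, and the conditioned path is stochastically increasing in $f$ and in the values at the endpoints. These facts pass to general $\cT$ by approximation. Moreover, for $g$ in the Cameron--Martin space, the change of measure formula and Jensen's inequality give
\begin{equation}\label{CM}
\log P(f-g)\ge\log P(f)+\sigma^{-2}\Big(\E^f\!\int g'\,dB-\frac12\int g'^2\Big).
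\end{equation}

\begin{lemma}\label{lem:wall}
Suppose $f(t)\ge-\kappa(\langle t\rangle)$ on $\cT$, where $\kappa\ge0$ is concave and nondecreasing.
\begin{enumerate}[(a)]
\item $\E^f(B_t)_-\le\kappa(\langle t\rangle)+2\sigma\sqrt{\langle t\rangle}$ for $0<t<T$.
\item Let $0<\rho\le T/2$, $b\ge0$ and $g_\rho(t)=\min(\langle t\rangle/\rho,1)$. Then
\[
P(f-bg_\rho)\ge P(f)\exp\big(-Cb(\kappa(\rho)+\sqrt\rho+b)/\rho\big).
\]
\end{enumerate}
If $\kappa(t)=A\sqrt t$ with $A\ge1$, then also:
\begin{enumerate}[(a)]\setcounter{enumi}{2}
\item If $T_0\le\langle t\rangle\le T_1$ on $\cT$, then $P(f)\ge\exp(-CA^2\log(2T_1/T_0))$.
\item If $T=\infty$ and $\cT\subset[1,\infty)$, then $P(f-At^{1/4})\ge e^{-CA^2}P(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $T<\infty$, and let $l$ be an affine majorant of $\kappa(\langle\cdot\rangle)$ that touches it at $t$. By monotonicity, the conditioned path dominates the bridge from $-l(0)$ to $-l(T)$ conditioned to stay below $-l$. That process is $-l$ minus a Brownian excursion. The excursion is a three-dimensional Bessel bridge, so its mean at $t$ is at most $\sigma\sqrt{3\langle t\rangle}$. Letting $T\to\infty$ gives the other case.

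(b) Use \eqref{CM} and (a). We have $\int g_\rho'\,dB=(B_\rho+B_{T-\rho})/\rho$, without the second term if $T=\infty$, and $\int g_\rho'^2\le2/\rho$.

(c) Cover $\cT$ by $O(\log(2T_1/T_0))$ intervals on each of which $\langle t\rangle$ varies by a factor of at most $2$. By scaling, $B\le-A\sqrt{\langle t\rangle}$ on one such interval with probability at least $e^{-CA^2}$. Apply FKG.

(d) For $t\ge1$ we have $t^{1/4}\le\sum_{k\ge0}2^{(k+1)/4}g_{2^k}(t)\ll t^{1/4}$. Apply (b) successively with $\rho=2^k$ and $b=A2^{(k+1)/4}$. All intermediate ceilings exceed $-CA\sqrt t$, so step $k$ costs $O(A^22^{-k/4})$ in the exponent.
\end{proof}

Now let $f_j\in(-\infty,\infty]$ for $j\ge1$, and $f_0=\infty$. Let $k^f(i,x;j,z)$ be the density at $z$, at time $j$, of the Gaussian walk started from $x$ at time $i$, on the event that it is at most $f$ at all times in $[i,j]$. For an integer $r$ put
\[
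q^f(i,x)=\int k^f(i,x;r^5,z)\,dz,\qquad u_r^f(i,x)=\frac{q^f(i,x)}{q^f(0,0)}.
\]
The function $u_r^f$ is nonincreasing in $x$.

\begin{lemma}\label{lem:ratio}
If $1\le i\le r$, $|x|\le4r$, $j>r^5$ and $q^f(0,0)\ge e^{-\sqrt r}$, then for all $z$,
\[
k^f(i,x;j,z)=(1+O(1/r))\,u_r^f(i,x)\,k^f(0,0;j,z)+O(e^{-cr}).
\]
\end{lemma}

\begin{proof}
Put $T=r^5$. Let $k(x,y)$ be $k^f(i,x;T,y)$ with the constraints at the two endpoints removed. Differentiation gives $\sigma^2\partial_x\log k=\E B_{i+1}-x$, where the mean refers to the conditioned bridge. Raising $y$ by $\varepsilon$ does not lower this mean. It raises it by at most $\varepsilon/(T-i)$, because subtracting a linear function restores the endpoint and lowers the ceiling. Hence $0\le\partial_y\partial_x\log k\ll1/T$. For $|x|,|x'|\le4r$ and $|y|,|y'|\le r^3$ it follows that
\[
k(x,y)k(x',y')=(1+O(1/r))\,k(x,y')k(x',y).
\]
Restore the endpoint constraints and multiply by the bounded function $k^f(T,y;j,z)$. Integrate over $y$ and $y'$, and then over $x'$ against $k^f(0,0;i,x')$. The excluded ranges contribute $O(e^{-cr})$ by Gaussian tail bounds. We obtain
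\[
k^f(i,x;j,z)q^f(0,0)=(1+O(1/r))\,q^f(i,x)k^f(0,0;j,z)+O(e^{-cr}).\qedhere
\]
\end{proof}

\subsection{The tilted walk}

Let $(S_j)$ have independent steps $\beta\log\phi(U)-\beta x_0$ with $U\sim\nu$. The steps are centered, have variance $\sigma^2$, and have exponential moments near zero. For any such walk the Koml\'os--Major--Tusn\'ady theorem \cite{KMT} gives a coupling with
\begin{equation}\label{KMT}
\pr\Big(\max_{j\le T}|S_j-B_j|>C\log T+x\Big)\ll e^{-cx}\qquad(T\ge2,\ x\ge0).
\end{equation}
The step density lies in $L^{3/2}$, so a sum of four steps has a bounded continuous density. Let $f_m$ be the density of a sum of $m$ steps, where $8\mid m$. Richter's local limit theorem \cite[Chapter 7]{IL} gives $f_m(s)=(1+O(m^{-1/5}))\fg_m(s)$ for $|s|\le2m^{3/5}$. For $|s|\ge m^{3/5}/2$, splitting the sum into two halves and using Chernoff's bound gives $f_m(s)\ll e^{-cm^{1/5}}$. Thus
\begin{equation}\label{LLT}
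f_m(s+s')=(1+O(m^{-1/10}))\fg_m(s)+O(e^{-cm^{1/5}})\qquad(s\in\R,\ |s'|\le4m^{1/4}).
\end{equation}
Put $\psi(s)=e^{-s}\ind_{s\ge0}$. For a Borel set $\Gamma\subset\R^{T+1}$, let $k_\Gamma(x,z)$ be the density of $B_T$ at $z$ on the event $(B_j)_{j=0}^T\in\Gamma$, when $B_0=x$.

\begin{lemma}\label{lem:walk}
Let $8\mid m$, $2m\le T\le\exp(m^{1/8})$, $|y|\le m^{1/4}$ and $|S_0-x|\le1$. Then
\[
\E\big[\psi(S_T-z-y);\ (S_j)\in\Gamma\big]\le(1+Cm^{-1/10})\,k_{\Gamma^{3m}}(x,z)+Ce^{-cm^{1/5}}.
\]
The reverse inequality holds with $\Gamma^{-3m}$ in place of $\Gamma^{3m}$ and $-C$ in place of $C$.
\end{lemma}

\begin{proof}
Except with probability $O(e^{-cm})$, the walk moves by less than $m$ during its last $m$ steps. So in the path constraint we may freeze it at time $T-m$, at the cost of replacing $\Gamma$ by $\Gamma^{\pm m}$. Averaging over the last $m$ steps then gives the factor
\[
\int_0^\infty e^{-s}f_m(z+y+s-S_{T-m})\,ds.
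\]
By \eqref{KMT} we may suppose that $|S_j-B_j|\le m^{1/4}$ for $j\le T-m$. By \eqref{LLT}, the factor is then $\fg_m(z-B_{T-m})$ up to the stated errors. Finally, unfreeze the Gaussian path, changing the neighborhood by a further $m$. This changes the density by $O(e^{-cm})$, since $\fg_{T-m}$ is bounded.
\end{proof}

\subsection{Equidistribution}

Let $\ell$ have law proportional to $1/\ell$ on the integers in $[d,d+V)$, where $1\le V\le7d$. Summation by parts gives
\begin{equation}\label{expsum}
|\E e(\ell t)|\ll\frac1{V\|t\|}.
\end{equation}

\begin{lemma}\label{lem:equi}
Let $t\in\T^k$, let $R\ge2$ be an integer, and let $Q\ge R^{k+2}$. If $\delta_Q(t)\ge Q/V$, then $\ell t$ lies in each cube of side $1/R$ with probability $(1+O(1/R))R^{-k}$. In particular,
\[
\E\prod_{l\le k}e^{-\lambda}\phi(\ell t_l)^\beta=1+O(1/R).
\]
\end{lemma}

\begin{proof}
The Erd\H os--Tur\'an--Koksma inequality \cite{DT} bounds the discrepancy of the law of $\ell t$ by a constant times
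\[
\frac1Q+\sum_{0<|\xi|_\infty\le Q/k}\frac{|\E e(\ell\,\xi\cdot t)|}{\prod_l\max(1,|\xi_l|)}\ll\frac{(\log Q)^k}Q\ll R^{-k-1}.
\]
The last assertion follows because $\phi^\beta$ is Lipschitz.
\end{proof}

\subsection{Cycle lengths at coarse scale}

We fix a \emph{limit space} that carries a Poisson process $L_1^\infty\le L_2^\infty\le\cdots$ on the positive integers with intensity $1/\ell$, and an independent Poisson--Dirichlet$(1)$ sequence $\theta_1>\theta_2>\cdots$. Put
\[
w_j^\infty=\log L_j^\infty-j,\qquad w_j'=\log\theta_{j+1}+j.
\]
Arratia and Tavar\'e \cite{AT} showed that the cycle lengths up to $M$ are within total variation distance $\exp(-(1+o(1))\frac NM\log\frac NM)$ of the Poisson points up to $M$, as $N/M\to\infty$. The other standard facts used here are in \cite{ABT}.

\begin{lemma}\label{lem:couple}
For each $N$ there is a coupling in which the following hold with probability $1-O(1/n)$.
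\begin{enumerate}[(i)]
\item The cycle lengths up to $N^{0.4}$ are the Poisson points up to $N^{0.4}$. Also $|L_{K+1-j}-N\theta_j|\le n$ whenever either term exceeds $N^{0.6}$.
\item For $0\le s\le s'\le n$, the number of $j$ with $\log L_j\in[s,s']$ differs from $s'-s$ by at most $C(\log n)^2\sqrt{1+s'-s}$.
\item $K\le2n$ and $L_K-L_{K-1}\ge10N/n^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take independent uniform variables $U_k$, and put $N_0=N$, $N_k=\lfloor N_{k-1}U_k\rfloor$. The differences $N_{k-1}-N_k$ are the cycle lengths in size-biased order. The sequence $\theta$ is the decreasing rearrangement of $U_1\cdots U_{k-1}(1-U_k)$, and $0\le NU_1\cdots U_k-N_k\le k$. Stop at $k=\lfloor n/2\rfloor$. With probability $1-O(1/n)$ we have $N^{0.45}\le N_k\le N^{0.55}$ and $1-U_l\ge n^{-2}$ for $l\le k$. Given all the $U_l$, choose a uniform permutation of the remaining $N_k$ letters and apply \cite{AT} to it.

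(ii) For lengths up to $N/n$, use \cite{AT}, Chernoff's bound and a union bound over integer $s,s'$. The factorial moments of the cycle counts are at most the Poisson ones. Hence at most $(\log n)^2$ cycles are longer than $N/n$, with the required probability.

(iii) The bound on $K$ follows from (ii), and gives $L_K\ge N/2n$. The expected number of pairs of cycles longer than $N/3n$ whose lengths differ by less than $10N/n^3$ is $O(n^{-2})$.
\end{proof}

Let $D_0=N2^{-k_0}$, where $n^4\le2^{k_0}<2n^4$. Divide $[1,N)$ into \emph{blocks} by cutting at the numbers $2^k\le\sqrt N$, the numbers $N2^{-k}\ge2\sqrt N$, and the multiples of $D_0$. For $j<K$ let $[d_j,d_j+V_j)$ be the block containing $L_j$. Then
\begin{equation}\label{width}
d_j/(2n^4)\le\min(d_j,D_0)\le V_j\le7d_j .
\end{equation}
Let $\cF_0$ be generated by $K$ and these blocks. Call the blocks \emph{regular} if they arise from some permutation satisfying (ii) and (iii). This has probability $1-O(1/n)$, and we assume it from now on.

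Shuffle $L_1,\dots,L_{K-1}$ uniformly within each block, call the result $\ell_1,\dots,\ell_{K-1}$, and put $\ell_K=N-\sum_{j<K}\ell_j$. For every choice of the $\ell_j$ in their blocks, (iii) shows that $\ell_K$ is strictly the largest, and is constant up to a factor $1+O(n^{-2})$. By Cauchy's formula, the conditional law of the list is proportional to $(\ell_1\cdots\ell_K)^{-1}$. At a cost of $O(n^{-2})$ in total variation, we may therefore assume that
\begin{quote}
given $\cF_0$, the variables $\ell_1,\dots,\ell_{K-1}$ are independent, with laws proportional to $1/\ell$ on their blocks.
\end{quote}
Put $A=(\log n)^5$, $\bw_0=0$, $\bw_K=n-K$, and $\bw_j=\log d_j-j$ for $1\le j<K$. Then $0\le w_j-\bw_j<3$, and regularity gives
\begin{equation}\label{reg}
|\bw_j-\bw_k|\le A\sqrt{|j-k|},\qquad\#\{j:x\le d_j\le xe^s\}\le1.01s+O(A^2).
\end{equation}

\subsection{Moments of partial products}

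Define
\[
X_j(t)=\sum_{k\le j}\log\phi(\ell_kt),\qquad H_j=\beta X_j-\lambda j-\log d_j\quad(j<K),\qquad H=\beta X_K-\lambda K-n.
\]
These functions are even, and $\max H=\beta M_N-n-\lambda K$.

\begin{lemma}\label{lem:one}
Condition on $\cF_0$ and let $j<K$. For Borel $\cA\subset\T$,
\begin{equation}\label{one1}
\E\int_\cA e^{\beta X_j-\lambda j}\le e^{CA^2}\Leb(\cA)^{1/6}.
\end{equation}
If $d\ge\min(N,8Kd_j)$ and $\cA$ is a union of intervals $I$ of length $1/d$ with disjoint interiors, then
\begin{equation}\label{one2}
\E\sum_I\max_Ie^{\beta X_j-\lambda j}\le e^{CA^2}d\,\Leb(\cA)^{1/7}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $t$ and put $\delta=\delta_{n^3}(t)$. If $d_k\ge2n^7/\delta$, then $\E e^{-\lambda}\phi(\ell_kt)^\beta=1+O(1/n)$ by Lemma \ref{lem:equi}. There are at most $1.01\log(1/\delta)+O(A^2)$ other indices. For these we use \eqref{num} and $\phi^\beta\le2^{\beta-2}\phi^2$:
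\[
\E e^{-\lambda}\phi(\ell_kt)^\beta\le e^{0.8}\big(1-\E\cos2\pi\ell_kt\big).
\]
The cosine is nonnegative if $d_k\|t\|\le1/32$. Its mean is $O(1/n)$ if $d_k\|t\|\ge n^5$, by \eqref{expsum} and \eqref{width}. Only $O(A^2)$ indices lie between these ranges. Hence
\[
\E e^{\beta X_j(t)-\lambda j}\le e^{CA^2}\sum_{1\le\xi\le n^3}\|\xi t\|^{-0.81},
\]
and integration gives \eqref{one1}.

The trigonometric polynomial $P(t)=\prod_{k\le j}(1-e(\ell_kt))$ has degree at most $d$. H\"older's inequality and Bernstein's inequality $\|P'\|_\beta\le2\pi d\|P\|_\beta$ give
\[
\sum_I\max_I|P|^\beta\le d\int_\cA|P|^\beta+\beta\int_\cA|P|^{\beta-1}|P'|\ll d\Big(\int_\cA|P|^\beta\Big)^{1-1/\beta}\Big(\int_\T|P|^\beta\Big)^{1/\beta}.
\]
Take expectations, apply H\"older's inequality again, and use \eqref{one1}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Clusters and their intensity}

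Let $r$ be a power of $2$ with $n^{1/10}/4\le r\le4n^{1/10}$. Set
\[
h=r^{1/100},\quad R=2^{\lceil r^{1/50}\rceil},\quad Q=\exp(r^{1/25}),\quad a=r^{1/4},\quad D=N2^{-r},\quad\Delta=\frac1{RD}.
\]
Each of $A^3,h,\log R,\log Q,a$ is negligible compared with the next. By \eqref{one2} with $d=\lceil8Kd_j\rceil$ and $\cA=\T$,
\begin{equation}\label{ceiling}
\pr\big(H_j(t)>a\text{ for some }j<K\text{ and }t\in\T\,\big|\,\cF_0\big)\le e^{-a/2}.
\end{equation}

Let $i$ and $J$ be the numbers of indices $j<K$ with $d_j<2^r$ and $d_j<D$, respectively, and put $i'=K-J$. Both $i$ and $i'$ are $(\log2+o(1))r$. Let $\cF_r$ be generated by $\cF_0$, by $\ell_1,\dots,\ell_i$, and by the integers $\lfloor\ell_j/D\rfloor$ for $j<K$. Given $\cF_r$, the $\ell_j$ with $i<j<K$ are independent, with laws proportional to $1/\ell$ on intervals of width at least $2^r$. Also $\cF_r\subset\cF_{2r}$.

A \emph{cell} is a nonempty set $[k\Delta,(k+1)\Delta)\cap[0,1/2]$ with $k\in\Z$. The cells at scale $r$ refine those at scale $2r$. For a Borel set $\Gamma$ of paths indexed by $[i,J]$, let
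\[
\cN_r(\Gamma,y)=\#\big\{\text{cells containing a point $t$ with }(H_j(t))_{i\le j\le J}\in\Gamma\text{ and }H(t)\ge y\big\}.
\]
Let $\Gamma_b$ be the set of paths that are everywhere at most $b$. Let $\Gamma_{b,b'}$ be the set of paths that are at most $b'$ on $[i_{2r},J_{2r}]$ and at most $b$ elsewhere. Here the subscript $2r$ indicates the scale.

Put $\alpha_j=2^{-r}\lfloor\ell_j/D\rfloor$ for $j<K$, and $\alpha_K=1-\sum_{j<K}\alpha_j$. Note that $\alpha_j=0$ for $j\le J$. With independent uniform phases $U_j$, define
\[
S(t)=\beta X_i(t)-\beta x_0i,\qquad S'=\beta x_0i'-\max_{0\le s\le(1-1/R)N\Delta}\ \sum_{J<j\le K}\beta\log\phi(U_j+\alpha_js).
\]
These give two $\cF_r$-measurable measures on $\R$:
\[
\cZ_r(E)=\int_0^{1/2}e^{i+S(t)}\ind_{S(t)\in E}\,dt,\qquad\cZ_r'(E)=\frac1{N\Delta}\E_U\big[e^{i'-S'};\ S'\in E\big].
\]
Let $\tilde k_\Gamma(x,z)$ be the density of $B_J$ at $\bw_K+z$ on the event $(B_j-\bw_j)_{i\le j\le J}\in\Gamma$, when $B_i=x$. Define
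\[
\Phi_r(\Gamma)=\iint\tilde k_\Gamma(x,z)\,\cZ_r(dx)\,\cZ'_r(dz).
\]

\begin{prop}[Counting high points]\label{prop:count}
On an $\cF_r$-measurable event of probability $1-O(1/n)$, the following hold uniformly in $\Gamma$ and $|y|\le2h$, with
\[
\mu^\pm=(1\pm r^{-c})e^{-y}\Phi_r(\Gamma^{\pm a/2})\pm e^{-h}.
\]
\begin{enumerate}[(a)]
\item $\mu^-\le\E[\cN_r(\Gamma,y)\mid\cF_r]\le\mu^+$.
\item If $\Gamma\subset\Gamma_{-a}$, then with conditional probability $1-O(1/n)$ we have $\mu^--n^3\le\cN_r(\Gamma,y)\le\mu^++n^3$, and no two counted cells are within distance $2^{-r}$.
\item If $\Gamma\subset\Gamma_{-a}$, then $e^{-\mu^+}-o(1)\le\pr(\cN_r(\Gamma,y)=0\mid\cF_r)\le e^{-\mu^-}+o(1)$.
\end{enumerate}
\end{prop}

Since $N\Delta=2^r/R$ does not depend on $N$, the same formulas define $\cZ_r$ and $\cZ'_r$ on the limit space. For $\cZ_r$ use the $i$ points $L_j^\infty<2^r$. For $\cZ'_r$ use the nonzero frequencies $2^{-r}\lfloor2^r\theta_j\rfloor$, $j\ge2$, and one more frequency that makes the sum equal to $1$; their total number is $i'$. On the limit space put
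\[
\Lambda_r(b)=\int u_r^{w^\infty}(i,x-b)\,\cZ_r(dx)\cdot\int u_r^{w'}(i',z-b)\,\cZ'_r(dz),\qquad\Lambda_r^\pm=\Lambda_r(\pm3a).
\]
A factor is set to $1$ if its index $i$ or $i'$ is outside $[1,r]$. The function $\Lambda_r(b)$ is nondecreasing in $b$.

\begin{prop}[Factorization]\label{prop:factor}
With probability $1-O(1/n)$ we have $\exp(-(\log n)^{12})\le p_N\le1$ and, for all $|b|,|b'|\le10a$,
\begin{gather}
(1-C/r)\Lambda_r(b-4)-e^{-cr}\le\Phi_r(\Gamma_b)/p_N\le(1+C/r)\Lambda_r(b+4)+e^{-cr},\label{factor}\\
\Phi_r(\Gamma_{b,b'})=(1+O(r^{-1/5}))\,\Phi_r(\Gamma_b).\label{inner}
\end{gather}
\end{prop}

\begin{prop}[Convergence of the intensity]\label{prop:conv}
As $r\to\infty$ through powers of $2$, both $\Lambda_r^+$ and $\Lambda_r^-$ converge almost surely to the same limit $\Xi\in(0,\infty)$.
\end{prop}

We first deduce the theorem from these propositions.

\begin{proof}[Proof of Theorem \ref{thm:main}]
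Let $\bar p$ be the value of $p_N$ for one configuration compatible with $\cF_r$, chosen $\cF_r$-measurably. The two ceilings agree for $j\le i$. They differ by at most $1/r$ for $j\ge K-r/4$, and by at most $3$ everywhere. So they differ by at most $12g_r$, in the notation of Lemma \ref{lem:wall} with $T=K$. After subtracting the chord from $(0,0)$ to $(K,\bw_K)$, part (b) of that lemma and \eqref{reg} give $\log(p_N/\bar p)=O(A/\sqrt r)=o(1)$.

Fix $x\in\R$ and put $y=\log\bar p+x$. By \eqref{ceiling}, the events $\{\max H<y\}$ and $\{\cN_r(\Gamma_a,y)=0\}$ agree up to probability $o(1)$. By \eqref{factor} and Proposition \ref{prop:conv}, $\Phi_r(\Gamma_b)/\bar p\to\Xi$ in probability, uniformly for $|b|\le2a$. Proposition \ref{prop:count}(a) therefore shows that $\cN_r(\Gamma_a\setminus\Gamma_{-a},y)=0$ with probability $1-o(1)$. Part (c), applied to $\Gamma_{-a}$, now gives
\[
\pr(\max H<\log\bar p+x)\longrightarrow\E\exp(-\Xi e^{-x}).
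\]
This is the distribution function of $G+\log\Xi$.

Finally, $\Lambda_r(0)$ is a function of $L^\infty$ times a function of $\theta$, and it tends to $\Xi$ almost surely. By Fubini's theorem we can fix a point $(L_*,\theta_*)$ such that
\[
\Xi(L^\infty,\theta)=\Xi(L^\infty,\theta_*)\,\Xi(L_*,\theta)/\Xi(L_*,\theta_*)
\]
almost surely, with all factors in $(0,\infty)$. This gives $\Xi=ZZ'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:factor}}

Bound a function on an interval by its initial value plus the integral of the modulus of its derivative. Since $\sum\alpha_j=1$, this gives, for every set $E$ of indices,
\begin{equation}\label{sob}
\E_U\max_{0\le s\le N\Delta}\prod_{j\in E}e^{-\lambda}\phi(U_j+\alpha_js)^\beta\ll N\Delta.
\end{equation}
Thus $\cZ'_r(\R)\ll1$. As $e^{i+S}=e^{\beta X_i-\lambda i}$, \eqref{one1} shows that $\cZ_r(\R)\le e^h$ with probability $1-O(1/n)$. The points $\theta_j$ have intensity $dx/x$ on $(0,1)$. Hence, with probability $1-O(1/n)$, none of those exceeding $2^{-r-1}$ is within $n/N$ of a multiple of $2^{-r}$. On this event and that of Lemma \ref{lem:couple}, the two definitions of $\cZ_r,\cZ'_r$ agree. We work on all these events.

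Let $w_j^*=w_{K-j}-\bw_K$ be the reversed ceiling, with $w_K^*=\infty$. By \eqref{reg} and Lemma \ref{lem:wall}(c), each of $p_N$, $q^w(0,0)$ and $q^{w^*}(0,0)$ is at least $\exp(-CA^2\log n)$. Also $p_N\le\fg_K(0)\le1$. Apply Lemma \ref{lem:ratio} once forwards and once backwards in time. For $|x|,|z|\le4r$ this gives
\begin{equation}\label{twice}
k^w(i,x;J,\bw_K+z)=(1+O(1/r))\,u_r^w(i,x)\,u_r^{w^*}(i',z)\,p_N+O(e^{-cr}).
\end{equation}
Since $0\le w_j-\bw_j<3$, the kernel $\tilde k_{\Gamma_b}(x,z)$ lies between the values of the left side at $(x-b+3,z-b+3)$ and at $(x-b,z-b)$.

By \eqref{num}, $S\le r$ and $S'\ge-r$. The set $x<-3r$ has $\cZ_r$-mass at most $e^{-2r}$. For $z>3r$ the kernels and the factors $u_r^{w^*}$ vanish, because the starting point is above the ceiling. So we may integrate \eqref{twice}.

For $j\le r^5$ we have $w_j=w_j^\infty$ and $|w_j^*-w'_j|\le N^{-1/2}$. Replacing $w^*$ by $w'$ changes $q(0,0)$ by $O(r^5N^{-1/2})$. Its effect on $q(i',z)$ is bounded by that of a unit shift in $z$. This proves \eqref{factor}.

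For \eqref{inner}, fix $x,z$. Both kernels vanish unless $x\le\bw_i+b$ and $\bw_K+z\le\bw_J+b$. In that case subtract the chord joining the endpoints. By \eqref{reg}, both ceilings then satisfy the hypothesis of Lemma \ref{lem:wall} on $[i,J]$, with $\kappa(t)=2A\sqrt t+20a$. They differ by at most $20a\,g_{r/2}$. Part (b) of the lemma shows that the ratio of the kernels is $1+O(aA/\sqrt r)$. \qed

\section{Counting high points}\label{sec:count}

In this section we prove Proposition \ref{prop:count}.

\subsection{Comparison with independent phases}

Let $s_I$ be the left endpoint of a cell $I$. Call a tuple of cells \emph{generic} if $\delta_Q(s_{I_1},\dots,s_{I_k})\ge2Q2^{-r}$. Then $\delta_Q\ge Q2^{-r}$ throughout $I_1\times\dots\times I_k$. The cells that are not generic by themselves have total length $O(Q^22^{-r})$.

For each generic cell take an independent uniform $\omega_I\in[0,1]$, and put $t_I=s_I+\omega_I/N$. The \emph{window} of $I$ is $t_I+[0,(1-1/R)\Delta]$. It lies in $I$, and distinct windows are at distance at least $\Delta/2R$.

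For $i<j<K$, sample $U_{j,I}$ uniformly, with fresh randomness, from the arc $[k/R,(k+1)/R)$ containing $\ell_jt_I$. Put
\[
U_{K,I}=Ns_I+\omega_I-\sum_{j\le i}\ell_js_I-\sum_{i<j<K}U_{j,I}\pmod1.
\]
Lemma \ref{lem:equi}, and the uniformity of the $\omega_I$, give the following.
\begin{equation}\label{dens}
\begin{gathered}
\text{Given $\cF_r$, for a generic tuple of fixed length,}\\
\text{the phases $(U_{j,I_l})_{i<j\le K,\,l}$ have joint density $1+O(K/R)$.}
\end{gathered}
\end{equation}
At a point $t=t_I+s/N$ of the window we have
\begin{equation}\label{phase}
\ell_jt=U_{j,I}+\alpha_js+O(K/R)\pmod1\qquad(i<j\le K).
\end{equation}

Call $I$ \emph{low} if $S(s_I)<-3r$. The product of the first $i$ factors has Lipschitz constant $e^{O(r)}$. So $S\le-3r+1$ on a low cell, and $S$ varies by $o(1/n)$ on any other cell.

Define the \emph{model field} on a window by replacing $S(t)$ with $S(s_I)$, and $\ell_jt$ with $U_{j,I}+\alpha_js$ for $j>i$. Put $\varepsilon=R^{-1/2}$. For a generic cell that is not low, let $E_I(\Gamma,y)$ be the event that at some point of the window the model path lies in $\Gamma$, the model value of $H$ is at least $y$, and all factors $\phi(U_{j,I}+\alpha_js)$ are at least $\varepsilon$. Let $\cN^*(\Gamma,y)$ be the number of these events that occur. At a point where all factors are at least $\varepsilon$, \eqref{phase} shows that the model and true partial sums differ by $o(1/n)$.

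Next modify the model by replacing each factor $\phi$ with $\max(\phi,\varepsilon)$, and $S(s_I)$ with $\max(S(s_I),-3r)$. The modified value of $H$ is at least the true value minus $2$. Call a generic cell \emph{bad} if the modified value is at least $-3h$ at a point where one of these replacements has an effect. Also call any cell bad if it contains a point with $H\ge-3h$ that lies in no window. If $\cN^{\rm bad}$ is the number of bad cells, then for $|y|\le2h$,
\begin{equation}\label{sandwich}
\cN^*(\Gamma^{-1},y+1/n)\le\cN_r(\Gamma,y)\le\cN^*(\Gamma^1,y-1/n)+\cN^{\rm bad}.
\end{equation}

By \eqref{one1}, with probability $1-O(1/n)$,
\begin{equation}\label{mass}
\cZ_r(\R)\le e^h,\qquad\int_{\text{non-generic cells}}e^{i+S}\le1/R.
\end{equation}
To count bad cells of the first kind, sum over the set of truncated factors and use Markov's inequality, \eqref{sob} and \eqref{dens}. On \eqref{mass}, their conditional expected number is
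\begin{equation}\label{trunc}
\ll e^{3h}\big(e^h((1+\varepsilon^\beta)^K-1)+e^{-2r}\big)\le1/R.
\end{equation}
The points of $[0,1/2]$ in no window are covered by a deterministic union of intervals $[k/N,(k+1)/N]$ of total length $O(1/R)$. Apply \eqref{one2} with $j=K-1$ and $d=N$, and bound the last factor by $2$. Given $\cF_0$, the expected number of bad cells of the second kind is then $O(e^{4h}R^{-1/7})$. By Markov's inequality, with probability $1-O(1/n)$,
\begin{equation}\label{bad}
\E[\cN^{\rm bad}\mid\cF_r]\le R^{-1/10}.
\end{equation}

\subsection{Resonant tuples}

Call a cell \emph{occupied} if $E_I(\Gamma_{-a+1},-2h-1)$ occurs. For $m\ge1$, let $\cR_m$ be the number of tuples $(I_0,\dots,I_m)$ of distinct occupied cells such that $(I_1,\dots,I_m)$ is generic but the whole tuple is not. Let $\cG$ be generated by $\cF_0$ and $\ell_1,\dots,\ell_i$.

\begin{lemma}\label{lem:res}
For fixed $m$, on the event \eqref{mass}, $\E[\cR_m\mid\cG]\le e^{-a/3}$.
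\end{lemma}

\begin{proof}
All probabilities are conditional on $\cG$. Call $t$ a \emph{peak} if $H(t)\ge-3h$ and $H_j(t)\le-a/2$ for $i\le j\le J$. The window of an occupied cell contains an interval of peaks of length $1/(NR)$. Hence
\begin{equation}\label{resint}
\E\cR_m\le(NR)^{m+1}\int\pr(t_0,\dots,t_m\text{ are peaks})\,dt_0\cdots dt_m.
\end{equation}
The integral is over the $\Delta/2R$-separated tuples in $[0,1/2]$ such that $\delta_Q(t_0)\ge Q2^{-r}$, $\delta_Q(t_1,\dots,t_m)\ge Q2^{-r}$, and
\[
\delta:=\min\Big\{\Big\|\sum_{l=0}^m\xi_lt_l\Big\|:\ \xi_0\ne0,\ |\xi|_1\le Q\Big\}\le3Q2^{-r}.
\]
For fixed $t_1,\dots,t_m$, the set of $t_0$ with $\delta\le\eta$ has measure at most $Q^{O(1)}\eta$.

\emph{Case 1: $\delta\ge\Delta/2R$.} Let $j_*$ be the number of $j<K$ with $d_j<3Q/\delta$. Then $j_*\ge i$. Since $3Q/\delta\le6QR^2D$, we have $j_*\le J+O(\log Q)$. If $t_0$ is a peak, the constraint at time $\min(j_*,J)$ gives
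\[
\beta X_{j_*}(t_0)-\lambda j_*\le\log(1/\delta)-a/2+o(a).
\]
Together with $H(t_0)\ge-3h$, this forces
\[
\prod_{j_*<j<K}e^{-\lambda}\phi(\ell_jt_0)^\beta\ge N\delta\,e^{a/2-o(a)}.
\]
For $j>j_*$ we have $V_j\ge\min(d_j,D_0)\ge Q/\delta$. So Lemma \ref{lem:equi} applies to all $m+1$ points when $j>j_*$, and to $t_1,\dots,t_m$ when $j>i$. Apply Markov's inequality to the last product multiplied by $\prod_{l\ge1}e^{H(t_l)+3h}$, bounding the factors with $j=K$ by a constant. The integrand in \eqref{resint} is at most
\[
N^{-m-1}\delta^{-1}e^{-a/2+o(a)}\prod_{l=1}^me^{i+S(t_l)}.
\]
The integral of $\delta^{-1}$ over the permitted $t_0$ is at most $nQ^{O(1)}$. By \eqref{mass}, this case contributes $e^{-a/2+o(a)}$ to \eqref{resint}.

\emph{Case 2: $\delta<\Delta/2R$.} We first claim that $\|t_0\pm t_l\|\ge2^{-2r}$ for $l\ge1$. For the plus sign, note that all the points are at distance at least $Q2^{-r-1}$ from $0$ and $1/2$. For the minus sign, suppose that $t_0=t_l+\tau$ with $\Delta/2R\le|\tau|<2^{-2r}$. The relation attaining $\delta$ becomes $\eta\cdot(t_1,\dots,t_m)+\xi_0\tau$, with $|\eta|_1\le Q$. Its norm is at least $Q2^{-r-1}$ if $\eta\ne0$, and at least $|\tau|$ if $\eta=0$. Both contradict $\delta<\Delta/2R$.

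Tilt the law of each $\ell_j$, $i<j<K$, by $\prod_{l\ge1}\phi(\ell_jt_l)^\beta$. The lengths remain independent. By Lemma \ref{lem:equi} and Fourier expansion,
\[
\widetilde\E e(\ell_jt_0)=(1+o(1))\sum_{\eta\in\Z^m}\prod_{l=1}^m\hat\nu(\eta_l)\ \E e\Big(\ell_j\Big(t_0+\sum_{l=1}^m\eta_lt_l\Big)\Big).
\]
Suppose $V_j\ge2^{3r}$, which excludes $O(r)$ indices. The terms with $|\eta|_1>Q/2$ contribute $o(1)$. By \eqref{expsum}, so do those with $\|t_0+\sum\eta_lt_l\|\ge2^{-2r}$. At most one term remains, since the difference of two would contradict $\delta_Q(t_1,\dots,t_m)\ge Q2^{-r}$. By the claim and the bound on $\delta_Q(t_0)$, that term has $|\eta|_1\ge2$. Thus \eqref{num} gives $\widetilde\E\cos2\pi\ell_jt_0\ge-0.75$.

On the other hand, if $t_0$ is a peak, then Jensen's inequality gives
\[
x_0-o(1)\le\frac{X_K(t_0)}K\le\frac12\log\Big(2-\frac2K\sum_{j\le K}\cos2\pi\ell_jt_0\Big).
\]
By \eqref{num}, the average cosine is then below $-0.8$. By Hoeffding's inequality this has tilted probability at most $e^{-cn}$. The integrand in \eqref{resint} is therefore at most $N^{-m}e^{O(h)-cn}\prod_{l\ge1}e^{i+S(t_l)}$. The permitted $t_0$ have measure at most $Q^{O(1)}2^r/N$. This case contributes $e^{O(r)-cn}$.
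\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}

Choose $m_N\to\infty$ sufficiently slowly. By Lemma \ref{lem:res} and Markov's inequality, with probability $1-O(1/n)$ we have \eqref{mass}, \eqref{bad}, and
\begin{equation}\label{Rm}
\E[\cR_m\mid\cF_r]\le e^{-a/5}\qquad(m\le m_N).
\end{equation}
Condition on $\cF_r$ and work on this event. Let $|y|\le2h+1$. Write $\pr^*$ for the law under which the phases are exactly independent and uniform, and put
\[
\mu=\mu(\Gamma,y)=\sum_I\pr^*(E_I(\Gamma,y)).
\]
By \eqref{sob} and \eqref{mass}, $\mu\le e^{O(h)}$. By \eqref{dens}, $\E\cN^*=(1+O(K/R))\mu$.

\emph{The mean.} By \eqref{trunc}, dropping the requirement that the factors be at least $\varepsilon$ changes $\mu$ by $O(1/R)$. Once it is dropped, tilt the phases with $i<j\le J$ by $\nu$. This produces the walk $(S_j)$ started from $S_i=S(s_I)$. In the model, $H_j=S_j-\bw_j$, and the maximum of $H$ on the window is $S_J-S'-\bw_K$. The density of the original law with respect to the tilted law is $\exp(S_i-S_J-(J-i))$. Since $J+\bw_K=n-i'$, the probability of the event is
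\[
\frac{e^{-y}}N\,e^{i+S(s_I)}\,\E\Big[e^{i'-S'}\psi(S_J-\bw_K-S'-y);\ (S_j-\bw_j)_{i\le j\le J}\in\Gamma\Big].
\]
Condition on $S'$ and apply Lemma \ref{lem:walk} with $m=8\lfloor a/80\rfloor$ and $x=S(t)$, for each $t\in I$. Average over $t\in I$ and sum over $I$. The omitted cells have $\cZ_r$-mass $O(1/R)$, by \eqref{mass} and the definition of low cells. We obtain
\[
(1-r^{-c})e^{-y}\Phi_r(\Gamma^{-a/3})-R^{-1/2}\le\mu(\Gamma,y)\le(1+r^{-c})e^{-y}\Phi_r(\Gamma^{a/3})+R^{-1/2}.
\]
With \eqref{sandwich} and \eqref{bad}, this proves (a).

\emph{Concentration.} Now let $\Gamma\subset\Gamma_{-a+1}$. By \eqref{dens} and \eqref{Rm},
\[
\E\cN^*(\cN^*-1)\le(1+O(K/R))\mu^2+e^{-a/5},\qquad\text{so}\qquad\Var\cN^*\le\mu+O(1).
\]
Chebyshev's inequality gives $|\cN^*-\mu|\le\mu/n+O(n^2)$ with probability $1-O(1/n)$. With the same probability, $\cN^{\rm bad}=\cR_1=0$. Two cells within distance $2^{-r}$ form a non-generic pair. So \eqref{sandwich} proves (b).

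\emph{Poisson approximation.} For (c) it suffices to show that $\pr(\cN^*=0)=e^{-\mu}+o(1)$. By the variance bound we may assume that $\mu$ is bounded. If $E_I$ is possible, the constraint at time $i$ gives $e^{i+S(s_I)}\le2^re^{-a+1}$. Hence
\[
\pr^*(E_I)\le\Delta2^re^{-a+O(h)}.
\]
In a non-generic tuple, some cell has a nonzero coefficient in a relation. Given the other cells, there are at most $Q^{O(1)}2^{-r}/\Delta$ choices for it. So the sum of $\prod\pr^*(E_{I_l})$ over non-generic tuples of a fixed length is $o(1)$. Let $N_l$ be the number of generic ordered $l$-tuples of cells counted by $\cN^*$, with $N_0=1$. By \eqref{dens}, $\E N_l=\mu^l+o(1)$.

Fix $k$, and let $\mathcal D$ be the event that some set of at most $k$ counted cells is non-generic. Off $\mathcal D$, the number $N_l$ is the $l$th falling factorial of $\cN^*$, for $l\le k$. On $\mathcal D$, take any generic $l$-tuple of counted cells. Append the new cells of a non-generic set one at a time, until the tuple first fails to be generic. This shows that $N_l\ind_{\mathcal D}\le\sum_{m<2k}\cR_m$ for $0\le l\le k$. By \eqref{Rm} and the Bonferroni inequalities,
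\[
\Big|\pr(\cN^*=0)-\sum_{l<k}\frac{(-\mu)^l}{l!}\Big|\le\frac{\mu^k}{k!}+o(1).
\]
Let $k\to\infty$. \qed

\section{Convergence of the intensity}\label{sec:conv}

In this section we prove Proposition \ref{prop:conv}. For each $r$ we use $N=\lfloor\exp(r^{10})\rfloor$, so that Propositions \ref{prop:count} and \ref{prop:factor} apply at both scales $r$ and $2r$. Parameters without a subscript refer to scale $r$. Put $\Upsilon_r=\Lambda_r^+-\Lambda_r^-\ge0$.

\begin{lemma}[Comparison of scales]\label{lem:rec}
With probability $1-O(r^{-c})$,
\begin{align}
\Lambda_r^-&\le(1+r^{-c})\Lambda_{2r}^-+e^{-h/2},\label{rec1}\\
\Lambda_{2r}^-&\le(1+r^{-c})\Lambda_r^++Cr^{1/20}\Upsilon_r+e^{-h/2},\label{rec2}\\
\Upsilon_{2r}&\ll r^{-1/10}(\Lambda_r^++\Lambda_{2r}^+)+e^{-h/2}.\label{rec3}
\end{align}
\end{lemma}

\begin{lemma}[Crude lower bound]\label{lem:crude}
$\pr(\Lambda_r^-\ge e^{-h/3})\to1$.
\end{lemma}

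\begin{proof}[Proof of Proposition \ref{prop:conv}]
The inequalities in Lemma \ref{lem:rec} involve only the limit space. By Borel--Cantelli, they almost surely hold for all large $r$. Put $z_k=\Lambda^+_{2^k}$. By \eqref{rec2} and \eqref{rec3},
\[
z_{k+1}\le z_k+C2^{-ck}(1+z_{k-1}+z_k+z_{k+1}),
\]
so $(z_k)$ is bounded. Then \eqref{rec3} gives $\Upsilon_r\to0$. By \eqref{rec1}, the bounded sequence $\Lambda_r^-$ is increasing up to summable errors, so it has a finite limit $\Xi$. Iterating \eqref{rec1} gives $\Lambda_r^-\ll\Xi+e^{-h/2}$ for all large $r$. Lemma \ref{lem:crude} now shows that $\pr(\Xi=0)=0$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:rec}}

Put $a'=a_{2r}\le1.2a$. At either scale write $\widehat\cN(\Gamma)=e^{-h}\cN(\Gamma,-h)/p_N$. We write $X\lesssim Y$ if $X\le(1+r^{-c})Y+O(e^{-2h/3})$ with probability $1-O(r^{-c})$. Proposition \ref{prop:count}(b), \eqref{factor} and the lower bound on $p_N$ give
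\begin{equation}\label{LLN}
\Lambda_r(b-a)\lesssim\widehat\cN_r(\Gamma_b)\lesssim\Lambda_r(b+a)\qquad(-9a\le b\le-a).
\end{equation}
The same holds at scale $2r$, with $a'$ in place of $a$.

By Proposition \ref{prop:count}(b), \eqref{inner} and \eqref{factor}, we have $\Lambda_r^-\lesssim\widehat\cN_r(\Gamma_{-2a,-6a})$. The cells counted here are $2^{-r}$-separated, so they lie in distinct cells of scale $2r$. Therefore
\[
\Lambda_r^-\lesssim\widehat\cN_{2r}(\Gamma_{-6a})\lesssim\Lambda_{2r}(-6a+a')\le\Lambda_{2r}^-.
\]
This proves \eqref{rec1}.

Next, \eqref{LLN}, \eqref{ceiling} and the nesting of the cells give
\[
\Lambda_{2r}^-\lesssim\widehat\cN_{2r}(\Gamma_{-2a'})\lesssim\widehat\cN_r(\Gamma_{-a})+\widehat\cN_r(\Gamma_a\setminus\Gamma_{-a}).
\]
The first term on the right is $\lesssim\Lambda_r^+$. For the second, use Proposition \ref{prop:count}(a), Markov's inequality given $\cF_r$, and \eqref{factor}. They show that it is
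\[
\lesssim r^{1/20}\,\Phi_r(\Gamma_{2a}\setminus\Gamma_{-2a})/p_N\lesssim r^{1/20}(\Upsilon_r+C\Lambda_r^+/r).
\]
This proves \eqref{rec2}.

For \eqref{rec3}, put $\Theta=\Gamma_{6a}\setminus\Gamma_{-6a}$ at scale $2r$, and $Y=\E[\cN_{2r}(\Theta,-h)\mid\cF_{2r}]$. The set $\Theta^{-a'/2}$ contains $\Gamma_{4a'}\setminus\Gamma_{-4a'}$. So \eqref{factor} and Proposition \ref{prop:count}(a) give, with probability $1-O(1/n)$,
\begin{equation}\label{gapY}
\Upsilon_{2r}\ll e^{-h}(Y+1)/p_N+\Lambda_{2r}^+/r.
\end{equation}
Let $\mathcal E\in\cF_{2r}$ be the event that $H_j\le a$ everywhere for all $j\le i_{2r}$. By \eqref{ceiling} it has probability at least $1-e^{-a/2}$. Let $\cN^{\rm late}$ be the number of cells of scale $2r$ on which some $H_j$ with $J_{2r}<j<K$ exceeds $a$. Apply \eqref{one2} with $d=\lceil8KR_{2r}d_j\rceil\ge1/\Delta_{2r}$. This gives $\E[\cN^{\rm late}\mid\cF_0]\le e^{-a/2}$, so $\E[\cN^{\rm late}\mid\cF_r]\le1$ with probability $1-O(1/n)$. On $\mathcal E$,
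\[
\cN_{2r}(\Theta,-h)\le\cN_r(\Gamma_{a,6a}\setminus\Gamma_{a,-6a},-h)+\cN^{\rm late}.
\]
Consequently, by Proposition \ref{prop:count}(a) and \eqref{inner},
\[
\E[Y\ind_{\mathcal E}\mid\cF_r]\ll e^h\Phi_r(\Gamma_{2a,7a}\setminus\Gamma_{2a,-7a})+1\ll e^hr^{-1/5}\Phi_r(\Gamma_{2a})+1.
\]
Apply Markov's inequality, losing a factor $r^{1/10}$, and then \eqref{factor} and \eqref{gapY}. This proves \eqref{rec3}. \qed

\subsection{Proof of Lemma \ref{lem:crude}}

It suffices to show that $\cN_r(\Gamma_{-4a},-h/10)\ge1$ with probability tending to one. Its conditional mean given $\cF_r$ is then at least $1/2$ with probability tending to one, and the lemma follows from Proposition \ref{prop:count}(a), \eqref{factor} and $p_N\le1$.

Put $\rho=\lfloor\sqrt h\rfloor$, $R_0=\lceil\exp(\rho^{1/4})\rceil$ and $Q_0=\exp(\rho^{1/2})$. Let $i_0$ be the number of $j$ with $d_j<2^\rho$. Both $i_0$ and $\log d_{i_0}$ are $(\log2+o(1))\rho$. Condition on $\cF_0$ and $\ell_1,\dots,\ell_{i_0}$. Since $\int|X_{i_0}|\ll\rho$, the set
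\[
\cA=\{t:\ X_{i_0}(t)\ge-C\rho,\ \delta_{Q_0}(t)\ge Q_02^{-\rho}\}
\]
has measure at least $1/2$ for a suitable $C$. On each arc $[k/R_0,(k+1)/R_0)$ let $\phi_0$ be the infimum of $\phi$, replaced by $0$ if this is less than $R_0^{-1/2}$. Put
\[
\tilde H_j(t)=\sum_{i_0<k\le j}(\beta\log\phi_0(\ell_kt)-\lambda)-\log d_j.
\]
Let $\zeta(t)$ be $\prod_{i_0<j<K}e^{-\lambda}\phi_0(\ell_jt)^\beta$ times the indicator of the event
\begin{equation}\label{crudeevent}
\tilde H_j\le-\rho/2\ \ (i_0\le j<K),\qquad\tilde H_j\le-5a\ \ (i\le j\le J),\qquad\tilde H_{K-1}\ge-\rho.
\end{equation}
By Lemma \ref{lem:equi}, $\E\zeta(t)=(1+o(1))\bar\zeta$ on $\cA$, where $\bar\zeta$ is the mean for independent uniform phases.

To bound $\bar\zeta$ from below, tilt by $\nu$ and use \eqref{KMT}. Except with probability $O(KR_0^{-1/2}+e^{-c\rho})$, replacing $\phi$ by $\phi_0$ changes the weight by a factor $1+o(1)$, and $\tilde H_j$ is within $\rho/100$ of
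\[
B_{j-i_0}-(\bw_j-\bw_{i_0})-\log d_{i_0}.
\]
Require this expression to end in $-\log d_{i_0}+[-1,0]$, and to be at most $-\log d_{i_0}-\sqrt{\min(j-i_0,K-1-j)}$ throughout. These conditions imply \eqref{crudeevent}. By \eqref{reg} and Lemma \ref{lem:wall}(c), they have probability at least $\exp(-CA^2\log n)$. Hence $\bar\zeta\ge\exp(-(\log n)^{12})$.

For $s,t\in\cA$ put $\delta=\min\{\|\xi_0t+\xi_1s\|:\xi_0\ne0,\ |\xi|_1\le Q_0\}$. If $\delta\ge Q_02^{-\rho}$, Lemma \ref{lem:equi} gives $\E\zeta(s)\zeta(t)=(1+o(1))\bar\zeta^2$. Otherwise let $j_*\ge i_0$ be the number of $j<K$ with $d_j<2n^4Q_0/\delta$. The constraint at time $j_*$ gives
\[
\zeta(t)\le d_{j_*}e^{-\rho/2}\prod_{j_*<j<K}e^{-\lambda}\phi(\ell_jt)^\beta.
\]
Drop all constraints at $s$. By \eqref{width} and Lemma \ref{lem:equi}, $\E\zeta(s)\zeta(t)\ll e^{-\rho/2}\min(N,n^4Q_0/\delta)$. The integral of this bound is at most $e^{-\rho/2}Q_0^{O(1)}=o(\bar\zeta^2)$. By Chebyshev's inequality, $\int_\cA\zeta>0$ with probability tending to one.

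Take $t\in\cA$ with $\zeta(t)>0$. Then $H_j(t)=\tilde H_j(t)+O(\rho)$ for $i_0\le j<K$. Moving $t$ by at most $1/(NR_0)$ changes these $H_j$ by $o(1)$. Since $\ell_K\gg N/n$, we can choose the move so that $\phi(\ell_Kt)\gg1/(nR_0)$. At the new point, $H\ge-O(\rho)\ge-h/10$, and $H_j\le-4a$ for $i\le j\le J$. By evenness we may take the point in $[0,1/2]$. \qed

\section{Fluctuations of the centering}\label{sec:clt}

Let $W$ be a standard Brownian motion, and let $B$ be an independent Brownian motion of variance $\sigma^2$. For $T\ge1$ put
\[
F(T;W)=-\log\pr(B_t\le W_t\text{ for }1\le t\le T\mid W).
\]
By Theorem \ref{thm:main}, the next two propositions imply Theorem \ref{thm:clt}. The constant $\gamma$ below is necessarily the one in Theorem \ref{thm:Lu}. In this section the letter $A$ is redefined as needed.

\begin{prop}\label{prop:F}
There are finite constants $\gamma$ and $v\ge1/(8\pi\sigma^4)$ such that
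\[
\frac{F(T;W)-\gamma\log T}{\sqrt{\log T}}\longrightarrow\mathrm N(0,v)\qquad\text{in law.}
\]
\end{prop}

\begin{prop}\label{prop:split}
There is a coupling with independent standard Brownian motions $W,W'$ such that, with $T=\lfloor n/3\rfloor$,
\[
\log p_N=-\tfrac12\log n-F(T;W)-F(T;W')+O_\pr((\log\log n)^2).
\]
\end{prop}

\subsection{Proof of Proposition \ref{prop:F}}

For $S,T\ge1$ put $W'_t=(W_{S+St}-W_S)/\sqrt S$, and define $B'$ in the same way. Let $A=1+\sup_{1\le t\le2ST}|W_t|/\sqrt t$. We claim that
\begin{equation}\label{add}
|F(ST;W)-F(S;W)-F(T;W')|\ll A^2.
\end{equation}
By FKG and Lemma \ref{lem:wall}(c), we may replace $ST$ by $S+ST$. The three events
\[
\{B\le W\text{ on }[1,S]\},\qquad\{B\le-A\sqrt{2S}\text{ on }[S,2S]\},\qquad\{B'\le W'\text{ on }[1,T]\}
\]
together imply $B\le W$ on $[1,S+ST]$. They are decreasing in the independent increments of $B$. Harris's inequality therefore gives the upper bound for $F(S+ST;W)$.

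Conversely, given that $B\le W$ on $[1,S+ST]$, Lemma \ref{lem:wall}(a) shows that $B_S\ge-CA\sqrt S$ with probability at least $1/2$. Thus
\[
e^{-F(S+ST;W)}\le2e^{-F(S;W)}\,\pr(B'\le W'+CA\text{ on }[1,T]\mid W).
\]
As $|W'_t|\le3A\sqrt t$ on $[1,T]$, Lemma \ref{lem:wall}(b) with $\rho=1$ removes the shift $CA$ at a cost $e^{CA^2}$. This proves \eqref{add}.

Put $Y_s=F(e^s;W)$, which lies in $L^2$ by Lemma \ref{lem:wall}(c). The variable $A$ is controlled by a maximum of $O(1+\log ST)$ uniformly subgaussian variables. So \eqref{add} couples $Y_{s+t}$ with the sum of independent copies of $Y_s$ and $Y_t$, with an error of $L^2$ norm $O(\log(2+s+t))$.

Start from $k$ independent copies of $Y_t$ and join them along a balanced binary tree. At each node, sample from the conditional law in this coupling given the two children, using fresh randomness. The errors at a given depth are independent. At depth $d$ there are at most $2^d$ of them, each of norm $O(\log(2+k2^{-d}t))$. Summing over depths gives
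\[
Y_{kt}=\sum_{l\le k}Y_t^{(l)}+\mathrm{Err},\qquad|\E\,\mathrm{Err}|\ll k\log(2+t),\qquad\Var(\mathrm{Err})\ll k\log^2(2+t).
\]
For fixed $t$ and general $s$, one further splitting adds an error of norm $O_t(\log s)$. It follows that $\gamma=\lim\E Y_s/s$ exists, and that $\E Y_t=\gamma t+O(\log(2+t))$. It also follows that, as $s\to\infty$, the variable $(Y_s-\E Y_s)/\sqrt s$ is within $L^2$ distance $O(\log(2+t)/\sqrt t)+o(1)$ of a normalized sum of independent centered copies of $Y_t$. Let $s\to\infty$ and then $t\to\infty$. We conclude that $v=\lim\Var(Y_s)/s$ exists and that the central limit theorem holds.

To bound $v$ from below, let $g(t)=\min(t,\sqrt t,\sqrt T)$, so that $\int g'^2=1+\frac14\log T$. We have $\int g'\,dB=\int B\,d\varkappa$, where the measure $\varkappa=-dg'$ is supported on $[1,T]$ and is at least $\frac14t^{-3/2}dt$ there. Given that $B\le W$ on $[1,T]$, the mean of $B_t$ is at most $W_t$, and it is at most $0$ by FKG. Apply \eqref{CM} to $-\varepsilon g$, and use $\E(W_t)_-=\sqrt{t/2\pi}$. This gives
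\[
\E F(T;W)-\E F(T;W+\varepsilon g)\ge\frac{\varepsilon\log T}{4\sigma^2\sqrt{2\pi}}-O_T(\varepsilon^2).
\]
By the Cameron--Martin formula for $W$ and the Cauchy--Schwarz inequality, the left side is at most
\[
\Big(\Var F(T;W)\,\big(e^{\varepsilon^2\int g'^2}-1\big)\Big)^{1/2}.
\]
Letting $\varepsilon\to0$ and then $T\to\infty$ gives $v\ge1/(8\pi\sigma^4)$. \qed

\subsection{Proof of Proposition \ref{prop:split}}

We have $\log L_j^\infty=\tau_j+O(1)$, where $(\tau_j)$ are the arrival times of a rate-one Poisson process. The sequence $\theta$ consists of the normalized points of a Poisson process with intensity $e^{-x}dx/x$. Hence $-\log\theta_j=\tau'_j+O(1)$ almost surely, for an independent rate-one process $(\tau_j')$. By \cite{KMT} there are independent $W,W'$ such that, almost surely,
\[
w_j^\infty=W_t+O(t^{1/4}),\qquad w'_j=W'_t+O(t^{1/4})\qquad(t\ge1,\ |t-j|\le1),
\]
with random implied constants. By Lemma \ref{lem:couple}, with probability $1-o(1)$ we have $w_j=w_j^\infty$ and $w_j^*=w_j'+o(1)$ for $j\le T$.

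Take $A=\log\log n$. With probability $1-o(1)$, the random constants above are at most $A$. By the law of the iterated logarithm, the four ceilings $w,w^*,W,W'$ are then also bounded in modulus by $A\sqrt t$ on $[1,T]$, with probability $1-o(1)$. Moreover $\max_j|w_j|+|n-K|\le A\sqrt n$ with probability $1-o(1)$. For this last bound, apply \cite{AT} and Doob's inequality to the lengths up to $N/n$, and Lemma \ref{lem:couple}(ii) to the rest. We work on these events.

Let $q=\pr(B_j\le w_j,\ 1\le j\le T)$, with the ceiling fixed, and define $q^*$ in the same way from $w^*$. Dropping the constraints between times $T$ and $K-T$ gives $p_N\ll n^{-1/2}qq^*$.

Conversely, FKG gives $p_N\ge\fg_K(n-K)P_1P_2P_3$. Here the $P_l$ are the probabilities that the bridge from $0$ to $n-K$ obeys the constraints on $[1,T]$, $(T,K-T)$ and $[K-T,K-1]$, respectively. We have $\fg_K(n-K)\ge n^{-1/2}e^{-CA^2}$, and $P_2\ge e^{-CA^2}$ by Lemma \ref{lem:wall}(c). Also
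\[
P_1=\E\Big[\frac{\fg_{K-T}(n-K-B_T)}{\fg_K(n-K)};\ B_j\le w_j,\ 1\le j\le T\Big]\ge e^{-CA^2}q.
\]
Indeed, by Lemma \ref{lem:wall}(a), $|B_T|\le CA\sqrt n$ with conditional probability at least $1/2$. Similarly $P_3\ge e^{-CA^2}q^*$. Hence $\log p_N=\log(n^{-1/2}qq^*)+O(A^2)$.

It remains to show that $\log q=-F(T;W)+O(A^2)$; the argument for $q^*$ is the same. If $B\le W$ on $[1,T]$, then $B_j\le w_j+Aj^{1/4}$ for $j\le T$. So Lemma \ref{lem:wall}(d) gives $e^{-F(T;W)}\le e^{CA^2}q$.

For the other direction, the bridges interpolating $B$ on the intervals $[j,j+1]$ are independent of $(B_j)$. With probability bounded below, the $j$th bridge stays below $j^{1/4}$ for every $j$. Therefore
\[
q\ll\pr(B_t\le W_t+2At^{1/4}\text{ on }[1,T]\mid W)\le e^{CA^2-F(T;W)},
\]
again by Lemma \ref{lem:wall}(d). \qed

\subsection{Proof of Corollary \ref{cor:coarse}}

The suprema of $|w_j^\infty|/j$ and $|w_j'|/j$ are almost surely finite, by the strong law of large numbers. Use Lemma \ref{lem:couple} when $\min(j,K-j)\le n/3$, and \eqref{reg} otherwise. We find that
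\[
w_j-\frac jK(n-K)\ge-A_N\min(j,K-j)\qquad(1\le j<K)
\]
for a tight sequence $A_N\ge1$. Rounding lowers the ceiling by less than $1$. Apply Lemma \ref{lem:wall}(b) with $T=K$, $\kappa(t)=A_Nt$ and $\rho=b=1$. \qed

\end{document}
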